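# A short linear-algebra proof of Pach's selection theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a self-contained proof, about one page long, of Pach's theorem on multicolored simplices. It uses no Tverberg-type theorem, selection lemma, regularity lemma, partition theorem or algebraic topology. After a projective normalization, each color has a positive fraction of its points in a small cluster around its own vector of a basis, and the sum of the basis vectors gives the required point. In a separate section we make the argument effective and obtain the constant $(100\sqrt{d+1})^{-(d+1)}$. This improves the previous bound $2^{-O(d^2\log d)}$ and matches the known upper bound up to lower-order terms in the exponent.

## 1. Introduction

A set in $\mathbb R^d$ is in *general position* if any $d+1$ of its points are affinely independent.

**Theorem 1** (Pach [P]). *For every $d\ge1$ there is $c_d>0$ with the following property. Let $P_1,\dots,P_{d+1}\subset\mathbb R^d$ be disjoint $n$-element sets whose union is in general position. Then there are a point $O$ and subsets $Q_i\subseteq P_i$ with $|Q_i|\ge c_dn$ such that every simplex with exactly one vertex in each $Q_i$ contains $O$ in its interior.*

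### Previous proofs

All previous proofs known to me have two stages.

1. **Find a point in a positive fraction of the multicolored simplices.** Pach uses the colored Tverberg theorem of Živaljević and Vrećica [ZV] and the fractional Helly theorem. The shorter route is Karasev's version [K] of Gromov's argument [Gr]. Both routes are topological.
2. **Pass from a positive fraction of the simplices to all simplices on large subsets.** Pach uses a weak hypergraph regularity lemma and repeated ham-sandwich cuts. One can instead use a density theorem for semialgebraic hypergraphs [FGLNP, FPS]. The version in [FPS] is proved by induction from Chazelle's cutting lemma.

Pach's constant is triply exponentially small in $d$. Karasev, Kynčl, Paták, Patáková and Tancer [KKPPT] streamlined the separation argument in stage 2 and obtained $2^{-2^{d^2+3d}}$. They also proved the upper bound $e^{-(1/2-o(1))d\ln d}$. The best previous lower bound I know is $2^{-O(d^2\log d)}$, due to Fox, Pach and Suk [FPS], who combine [K] with their density theorem.

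### What is new

Section 2 proves Theorem 1 without either stage. Beyond linear algebra and one-variable calculus, it uses only the standard facts about weak convergence of probability measures on a sphere.

That proof gives no numerical value of $c_d$. Section 3, which is not needed for Theorem 1, replaces the limit argument by a count.

**Theorem 2.** *Theorem 1 holds with $c_d=(100\sqrt{d+1})^{-(d+1)}$.*

Together with the upper bound of [KKPPT], this shows that the best constant is $e^{-(1/2+o(1))d\ln d}$.

### Sources of the ideas

The three lemmas below are known in substance, and each is proved here in full.

- Lemma 1 is the radial isotropic position of Forster [F] and Barthe [B].
- Lemma 2 is a case of Rado's theorem on independent transversals [R]. We prove it by a generic choice of vectors, in the spirit of Edmonds and Lovász.
- Lemma 3, used only for Theorem 2, is a weak form of Gurvits's mixed discriminant inequality [Gu1], proved by his method from [Gu2].

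Two recent papers use related tools for other problems. Bindua, Hatami, Karimi and Robere [BHKR] combine Forster's position, density points and restricted invertibility to prove a hyperplane avoidance theorem for one uncolored set. Ivanov [I] uses Gurvits's inequality to find multicolored bases of large determinant for a quantitative Helly theorem. To my knowledge, both the proof of Theorem 1 below and the bound of Theorem 2 are new.

## 2. Proof of Theorem 1

Put $m=d+1$ and $P=P_1\cup\dots\cup P_m$. For $p\in P$ let $\hat p=(p,1)\in\mathbb R^m$. By general position, any $m$ of these vectors form a basis.

Let $S$ be the unit sphere of $\mathbb R^m$, and let $\pi_W$ be the orthogonal projection onto a linear subspace $W$. Call a tuple $(\mu_1,\dots,\mu_m)$ of Borel probability measures on $S$ *isotropic* if

$$
\sum_{i=1}^m\int|\pi_Wx|^2\,d\mu_i(x)=\dim W\qquad\text{for every linear subspace }W\subseteq\mathbb R^m. \tag{1}
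$$

**Lemma 1.** *There is an invertible linear map $T$ such that, with $u(p)=T\hat p/|T\hat p|$, the uniform probability measures on $u(P_1),\dots,u(P_m)$ form an isotropic tuple.*

*Proof.* If $n=1$, map the vectors $\hat p$ to an orthonormal basis. For $n\ge2$, we minimize

$$
F(T)=\prod_{p\in P}|T\hat p|\qquad\text{subject to }\det T=1 .
$$

To see that the minimum exists, let $\delta>0$ be the least absolute determinant of $m$ of the vectors $\hat p$. By Hadamard's inequality, any $m$ of the numbers $|T\hat p|$ have geometric mean at least $\delta^{1/m}$. Hence so do any $mn-1\ge m$ of them. Thus $F(T)\ge\delta^{(mn-1)/m}|T\hat p|$ for every $p$. Since the vectors $\hat p$ span $\mathbb R^m$, the set $\{T:\det T=1,\ F(T)\le F(I)\}$ is compact.

Let $T$ be a minimizer, and let $W$ be a subspace of dimension $k$. The map $L_t=e^{-tk/m}(e^t\pi_W+\pi_{W^\perp})$ has determinant $1$, and

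$$
\log\frac{F(L_tT)}{F(T)}=-tkn+\frac12\sum_{p\in P}\log\Bigl(1+(e^{2t}-1)\,|\pi_Wu(p)|^2\Bigr).
$$

The derivative at $t=0$ must vanish. So $\sum_{p}|\pi_Wu(p)|^2=kn$, which is (1). ∎

**Lemma 2.** *For every isotropic tuple $(\mu_1,\dots,\mu_m)$ there is a basis $b_1,\dots,b_m$ of $\mathbb R^m$ with $b_i\in\operatorname{supp}\mu_i$.*

*Proof.* Let $E_i$ be the linear span of $\operatorname{supp}\mu_i$. Choose $x_i\in E_i$ so that $(x_1,\dots,x_m)$ has as many linearly independent subfamilies as possible.

Suppose some subfamily is dependent. Take a minimal one, $(x_j)_{j\in J}$. Its span $W$ has dimension $|J|-1$. There are $i\in J$ and $y\in E_i\setminus W$, since otherwise the left side of (1) would be at least $|J|$. Replace $x_i$ by $x_i+ty$ with $t\ne0$ small. All independent subfamilies stay independent. The subfamily indexed by $J$ becomes independent, because its other members form a basis of $W$. This contradicts our choice.

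So the determinant does not vanish identically on $E_1\times\dots\times E_m$. By multilinearity, it does not vanish identically on the product of the supports. ∎

**Returning to $\mathbb R^d$.** Say that sets $U_1,\dots,U_m\subseteq\mathbb R^m$ *enclose* a vector $o$ if every choice of $x_i\in U_i$ is a basis in which all coordinates of $o$ are positive. Let $\mu_1,\dots,\mu_m$ be the measures from Lemma 1.

> $(*)$ If $U_1,\dots,U_m$ enclose a vector $o$ and $\mu_i(U_i)\ge c>0$ for all $i$, then the conclusion of Theorem 1 holds for $P_1,\dots,P_m$ with constant $c$.

Indeed, let $Q_i=\{p\in P_i:u(p)\in U_i\}$, so that $|Q_i|\ge cn$. For any choice of $q_i\in Q_i$, the fixed vector $T^{-1}o$ is a combination of $(q_1,1),\dots,(q_m,1)$ with positive coefficients. In particular, $T^{-1}o=s\,(O,1)$ for some $s>0$ and $O\in\mathbb R^d$. Dividing by $s$ expresses $O$ as a convex combination of the affinely independent points $q_1,\dots,q_m$ with all coefficients positive. So $O$ is interior to their simplex.

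**Proof of Theorem 1.** Suppose the theorem fails in dimension $d$. Then for each $k\ge1$ there is a configuration, of some size, for which the conclusion fails with constant $1/k$. Lemma 1 turns it into an isotropic tuple $(\mu_1^k,\dots,\mu_m^k)$. Since $S$ is compact, along a subsequence each $\mu_i^k$ converges weakly to a probability measure $\nu_i$. The integrand in (1) is continuous, so $(\nu_1,\dots,\nu_m)$ is isotropic.

By Lemma 2 there is a basis with $b_i\in\operatorname{supp}\nu_i$. Put $o=b_1+\dots+b_m$. All coordinates of $o$ in this basis equal $1$. By continuity, sufficiently small open balls $U_i$ around the $b_i$ enclose $o$. Since $U_i$ is open and meets the support of $\nu_i$, along the subsequence we have

$$
\liminf_k\mu_i^k(U_i)\ge\nu_i(U_i)>0 .
$$

So for some large $k$ we have $\mu_i^k(U_i)\ge1/k$ for all $i$. By $(*)$, this contradicts the choice of the $k$-th configuration. ∎

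## 3. The explicit constant

Let $\mu_1,\dots,\mu_m$ be the measures from Lemma 1. Let $X$ be a random matrix with independent columns $x_i\sim\mu_i$. We need a quantitative form of Lemma 2.

**Lemma 3** (Gurvits). $\ \mathbb E(\det X)^2\ge e^{1-m}$.

*Proof.* The positive semidefinite matrices $A_i=\int xx^{\mathsf T}d\mu_i$ have trace $1$. Applying (1) to lines gives $\sum_iA_i=I$. By the Cauchy–Binet formula, $\mathbb E(\det X)^2$ is the coefficient $D$ of $t_1\cdots t_m$ in

$$
f_m(t_1,\dots,t_m)=\det(t_1A_1+\dots+t_mA_m).
$$

By continuity, it suffices to bound $D$ after replacing each $A_i$ by $(1-\varepsilon)A_i+\varepsilon I/m$, where $0<\varepsilon<1$. This preserves the traces and the sum. The $A_i$ are now positive definite. By Cauchy–Binet again, every monomial of degree $m$ has a positive coefficient in $f_m$.

For $k=m,\dots,2$, put $f_{k-1}=\partial f_k/\partial t_k\big|_{t_k=0}$. Each $f_k$ is homogeneous of degree $k$ in $t_1,\dots,t_k$, with all coefficients positive, and $f_1=Dt_1$.

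*Claim: $f_k(t)\ne0$ whenever $\operatorname{Re}t_1>0$ and $\operatorname{Re}t_2,\dots,\operatorname{Re}t_k\ge0$.*

For $k=m$, this holds because $\operatorname{Re}z^*(\sum t_iA_i)z>0$ for all nonzero $z\in\mathbb C^m$. Suppose it holds for some $k\ge2$, and fix such $t_1,\dots,t_{k-1}$. All roots of $f_k$, as a polynomial in $t_k$, have negative real part. By the Gauss–Lucas theorem, its derivative is nonzero at $0$. This is the claim for $k-1$.

We now show by downward induction that

$$
f_k(t)\ge e^{k-m}\,t_1\cdots t_k\qquad\text{for all }t_1,\dots,t_k>0. \tag{2}
$$

For $k=m$, let $z_1,\dots,z_m$ be an orthonormal eigenbasis of $\sum t_iA_i$. The matrix $a_{ij}=z_j^{\mathsf T}A_iz_j$ is doubly stochastic, so the weighted AM–GM inequality gives

$$
f_m(t)=\prod_j\sum_ia_{ij}t_i\ge\prod_j\prod_it_i^{a_{ij}}=\prod_it_i .
$$

For the induction step, fix $t_1,\dots,t_{k-1}>0$. Every root of $f_k$ in $t_k$ is a negative real number. Indeed, $0$ is not a root. If a root had argument $\theta\in(-\pi,\pi)$, rotating all $k$ variables by the angle $-\theta/2$ would, by homogeneity, give a zero forbidden by the claim.

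Thus $f_k=a\prod_{j=1}^k(1+r_jt_k)$ with $a,r_j>0$, and $f_{k-1}=a\sum_jr_j$. At $t_k=1/\sum_jr_j$, the inequality $1+x\le e^x$ gives

$$
f_k\le ea=e\,t_kf_{k-1}.
$$

So (2) for $k$ implies (2) for $k-1$. The case $k=1$ is the lemma. ∎

**Proof of Theorem 2.** Put

$$
c=(100\sqrt m)^{-m},\qquad r=\frac1{2m},\qquad\rho=\frac1{5m}.
$$

For invertible $X$, define the open parallelepipeds $B_i(X,s)=x_i+X\bigl((-s,s)^m\bigr)$.

*Step 1: the sets $B_1(X,r),\dots,B_m(X,r)$ enclose $o=x_1+\dots+x_m$.*

Choosing one vector from each set gives a matrix $X(I+E)$, where all entries of $E$ have absolute value less than $r$. So $E$ has operator norm less than $1/2$ on $\ell_\infty^m$, and $I+E$ is invertible. Write $\mathbf 1$ for the all-ones vector. The coordinate vector of $o=X\mathbf 1$ in the chosen basis is

$$
(I+E)^{-1}\mathbf 1=\mathbf 1+\sum_{j\ge1}(-E)^j\mathbf 1 .
$$

The last sum has $\ell_\infty$-norm less than $1$, so all coordinates are positive.

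By $(*)$, it remains to find an invertible $X$ with $\mu_i(B_i(X,r))\ge c$ for all $i$. Call $X$ *large* if $(\det X)^2\ge e^{-m}$. Call it *$i$-light* if it is large and $\mu_i(B_i(X,r))<c$.

*Step 2: $X$ is $i$-light with probability at most $(21\sqrt m)^mc$.*

Fix all columns except the $i$-th. Let $L\subseteq u(P_i)$ be the set of values of the $i$-th column that make $X$ $i$-light. For $x\in L$, write $B(x,s)$ for the corresponding set $B_i(X,s)$. Choose a maximal subset $N\subseteq L$ for which the sets $B(x,\rho)$, $x\in N$, are pairwise disjoint.

Each of these sets has volume at least $(2\rho)^me^{-m/2}$. Each lies in the ball of radius $1+m\rho=6/5$ about the origin. The unit ball has volume at most $(2\pi e/m)^{m/2}$, so

$$
|N|\le\Bigl(\frac{2\pi e}{m}\Bigr)^{m/2}(3m)^me^{m/2}=\bigl(3e\sqrt{2\pi m}\bigr)^m\le(21\sqrt m)^m .
$$

Let $y\in L$. By maximality, $B(y,\rho)$ meets $B(x,\rho)$ for some $x\in N$. So there are $\alpha_j,\beta_j\in(-\rho,\rho)$ with

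$$
(1+\alpha_i)y+\sum_{j\ne i}\alpha_jx_j=(1+\beta_i)x+\sum_{j\ne i}\beta_jx_j .
$$

Equivalently,

$$
y-x=\frac{\beta_i-\alpha_i}{1+\alpha_i}\,x+\sum_{j\ne i}\frac{\beta_j-\alpha_j}{1+\alpha_i}\,x_j .
$$

These coefficients have absolute value less than $2\rho/(1-\rho)=2/(5m-1)\le r$. Hence $y\in B(x,r)$.

So $L$ is covered by $|N|$ sets, each of $\mu_i$-measure less than $c$. This gives $\mu_i(L)\le(21\sqrt m)^mc$. Averaging over the other columns completes Step 2.

*Step 3: some large $X$ is not $i$-light for any $i$.*

The columns of $X$ are unit vectors, so $(\det X)^2\le1$. By Lemma 3,

$$
\Pr[X\text{ is large}]\ge e^{1-m}-e^{-m}>e^{-m}.
$$

By Step 2 and the inequality $m\le1.5^m$,

$$
\Pr[X\text{ is $i$-light for some }i]\le m\,(0.21)^m\le(0.315)^m<e^{-m}.
$$

So the required $X$ exists. ∎

## 4. Two consequences

**The order of the best constant.** The upper bound $e^{-(1/2-o(1))d\ln d}$ of [KKPPT, Theorem 2(1)] is stated for the variant of Theorem 1 with arbitrary $n$-element sets and closed simplices. Any constant valid in Theorem 1 is valid in that variant. To see this, perturb the points into general position, let the perturbation tend to zero, and pass to a subsequence along which the selected subsets are fixed and $O$ converges. By Theorem 2, the best constant in either version is therefore

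$$
e^{-(1/2+o(1))\,d\ln d}.
$$

**Colored Tverberg without topology.** If $n\ge k/c_d$, then each $Q_i$ has at least $k$ points. So there are $k$ vertex-disjoint multicolored simplices with a common interior point. This is the qualitative form of the theorem of Živaljević and Vrećica, which was the starting point of Pach's proof and is here a corollary. Matoušek, Tancer and Wagner [MTW] noted that all proofs of it known at the time were topological. For this corollary, the topological proofs give much better bounds on $n$.
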